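\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RE{\mathbb R}
\def\ve{\varepsilon}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\bn{\mathbf n}

\title[Polynomial life-times for wave dynamics]{Polynomial life-times for wave dynamics in a body of almost every shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a bounded open set $\Omega\subset\RE^3$ and $0<\ve<1$, we consider the wave equation
$$
(\ve^{-2}\chi_{\Omega}+\chi_{\RE^3\backslash\Omega})\partial_{tt}u=\Delta u\,.
$$
Such a body traps waves by total internal reflection. Every smooth strictly convex $\Omega$ has resonances whose life-times exceed all powers of the frequency, and the known decay rate of the local energy for general smooth shapes is logarithmic. We show that this behavior is exceptional. We apply to an arbitrary shape a small random deformation, of any prescribed finite smoothness, and keep the material homogeneous. Then, almost surely, the cut-off resolvent is polynomially bounded at \emph{all} real frequencies, the life-time of every resonance is bounded by a fixed power of its frequency, and the local energy of regular data decays polynomially in time. No convexity, topological or dynamical assumption is made.
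\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\RE^3$ be a bounded open set with $C^2$ boundary and let $\ve\in(0,1)$. Waves traveling with speed $\ve$ in $\Omega$ and with speed $1$ outside obey
\be\label{we}
(\ve^{-2}\chi_{\Omega}+\chi_{\RE^3\backslash\Omega})\partial_{tt}u=\Delta u\,.
\ee
The dilation $(t,x)\mapsto(\ve t,\ve x)$ turns \eqref{we} into the equation for the small body $\Omega_\ve=\ve\Omega$ studied by Mantile and Posilicano in \cite{MP1}. They prove that, up to times $\ve^{-\alpha}$ with $\alpha<1/11$, the small body acts as a point source driven by undamped oscillators, one for each eigenvalue of the Newton potential of $\Omega$. They expect the later dynamics to be ruled by the associated resonances, whose life-times are of order $1/\ve$, see \cite{MP2}. That picture concerns bounded frequencies. To know how long the body can hold a wave, one has to control all of its resonances.

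At high frequency the known answer is unfavorable. Popov and Vodev \cite{PV} proved that every $C^\infty$ strictly convex body has a sequence of resonances whose life-times grow faster than any power of the frequency $\lambda$. For a ball they grow exponentially, see \cite{MS}. For general smooth shapes, Bellassoued \cite{Be}, extending Burq's theorem for obstacles \cite{Bu}, obtained a bound $e^{C\lambda}$ and a logarithmic decay of the local energy. The ball shows that the exponential bound cannot be improved. In optics, on the other hand, it is well known that scattering by surface roughness limits the quality factor of actual resonators, see \cite{GPI}.

In this work we prove that, for almost every shape, the exponential is replaced by a power. The precise statements are Theorems \ref{T1}, \ref{T2} and \ref{T3}; we summarize them here. Start from any bounded open set $\Omega_0$ with $C^2$ boundary and put
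\be\label{Phi}
\Omega_\omega:=\Phi_\omega(\Omega_0)\,,\qquad \Phi_\omega(x):=x+\sum_{k\ge1}\omega_kX_k(x)\,.
\ee
The $\omega_k$ are independent and uniformly distributed in $[-1,1]$. The $X_k$ are trigonometric vector fields with amplitudes $\delta k^{-p}$, where $p\ge2$ is arbitrary and $\delta>0$ is as small as one likes. By taking $p$ large, the deformation is made small in any prescribed $C^m$-norm. There is a deterministic exponent $K$ such that, for almost every $\omega$, the body $\Omega_\omega$ has the following properties.

The outgoing resolvent satisfies, for every cut-off function $\chi$,
\be\label{intro1}
\big\|\chi\big(-\Delta-(\lambda+i0)^2(\ve^{-2}\chi_{\Omega_\omega}+\chi_{\RE^3\backslash\Omega_\omega})\big)^{-1}\chi\big\|\le C(1+|\lambda|)^{K+3}\qquad\text{for all }\lambda\in\RE\,.
\ee
Every resonance $z$, where the time dependence is $e^{tz}$, satisfies
\be\label{intro2}
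\re z\le-c\,(1+|z|)^{-K-2}\,.
\ee
For compactly supported data with $s$ more derivatives than the energy requires, the local energy norm is $O(t^{-s/(2K+6)})$. In particular, it decays faster than every power of $t$ for data in $C_c^\infty(\RE^3\backslash\overline\Omega_\omega)$.

By \cite{PV}, \eqref{intro2} fails for every $C^\infty$ strictly convex body. Hence ``almost every'' cannot be replaced by ``every'', and the deformations cannot be taken small in $C^\infty$. We do not compute $K$, and we do not claim uniformity as $\ve\searrow0$.

The proof is by contradiction. Suppose that a mode $e$ of frequency $\lambda$ is smaller than every power of $\lambda$ on an open set $O$, but not at a boundary point $y$ in sight of $O$. We show that, almost surely, $e$ is spectrally isolated and remains small on $O$ under all polynomially small changes of the shape. By reciprocity, any wave sent from $O$ must then have negligible Cauchy data wherever those of $e$ are not negligible. However, self-adjointness forces a beam sent from $O$ to be felt within $O(\log\lambda)$ wavelengths of $y$, whatever the rest of the body does. A unique continuation result from sets of positive measure, proved at that scale, shows that these two facts are incompatible. No description of the trapped rays is needed.

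Let us compare with earlier work. Polynomial bounds at all frequencies are known for convex or star-shaped bodies which are \emph{faster} than the background \cite{CPV,MS}, where trapping is absent. In the presence of trapping, the closest result is due to Lafontaine, Spence and Wunsch \cite{LSW}: for any fixed scatterer, a polynomial bound holds outside a set of frequencies of small measure. Spence, Wunsch and Zou \cite{SWZ} obtain such a bound at a given frequency for most single-signed perturbations of the wave speed. These results avoid the narrow resonances, so they imply neither \eqref{intro2} nor a decay rate. Sj\"ostrand \cite{Sj} uses random potentials to obtain Weyl laws for resonances, and Xiong \cite{X} proves that the resonances of a generic obstacle are simple. To our knowledge, no polynomial bound on all the life-times was known for typical shapes in the trapping regime.

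Several tools are borrowed. Differentiating a vanishing condition with respect to the geometry is the classical route to qualitative generic properties of eigenfunctions \cite{U,LZ}. Lemma \ref{gap} is a level spacing estimate of the kind proved for random potentials, by other methods, in \cite{Mi,DE}. The beam is the complex source beam of Deschamps \cite{De}. In the Appendix we use the frequency function of \cite{GL} with the weights of \cite{Ku,Zh}, and an iteration over scales inspired by \cite{Lo,LM}.

\begin{remark}
We work at unit size and with $\ve$ fixed. The results pass to the body $\Omega_\ve$ by dilation. By Fubini's theorem, almost every shape has the stated properties for almost every $\ve$, with $K$ depending on $\ve$.
\end{remark}

\section{Notation}
\par\noindent
$\bullet$ $a:=\ve^{-2}-1>0$ and $\rho:=1+a\chi_\Omega$; $\nu$ is the outer normal of $\Omega$.
\vskip5pt\par\noindent
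$\bullet$ $B(x,r)$ is an open ball in $\RE^3$, $B_r:=B(0,r)$, and $D(x',r)$ is an open disc in $\RE^2$. We write $x=(x',x_3)$ and $\langle z\rangle:=1+|z|$.
\vskip5pt\par\noindent
$\bullet$ $\|\cdot\|$ is an $L^2$-norm or the corresponding operator norm, and $\|\cdot\|_\rho$ is the norm of $L^2(\rho\,dx)$. $1_\Omega$ is the restriction to $\Omega$ and $1_\Omega^*$ is the extension by zero.
\vskip5pt\par\noindent
$\bullet$ $\mathcal G_z(x):=e^{-z|x|}/(4\pi|x|)$, $z\in\mathbb C$; $R_z$ is the convolution with $\mathcal G_z$.
\vskip5pt\par\noindent
$\bullet$ $[v](x):=|v(x)|+|\nabla v(x)|$ measures the Cauchy data of $v$ at $x$.
\vskip5pt\par\noindent
$\bullet$ $C,c>0$ are constants which may change from line to line. In Sections 3--5 they do not depend on $\omega$, nor on the indices $j,n$.
\vskip5pt\par\noindent
$\bullet$ Given a sequence $\lambda=\lambda_n\to\infty$, a quantity depending on $n$ is \emph{tempered} if it is $O(\lambda^m)$ for some $m$, and \emph{negligible} if it is $O(\lambda^{-m})$ for all $m$. For functions this refers to the indicated norm.
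\vskip5pt\par\noindent
$\bullet$ We often use the following elliptic estimate, and its rescalings. If $U'\Subset U$, $\kappa\ge1$ and $(\Delta+\kappa^2\rho)v=f$ in $U$, then
\be\label{ell}
\|v\|_{C^{1,1/2}(U')}\le C\kappa^4\big(\|v\|_{L^2(U)}+\|f\|_{L^6(U)}\big)\,.
\ee

\section{The model operator and the random shapes}
Equation \eqref{we} reads $\partial_{tt}u=Au$, where $A:=\rho^{-1}\Delta$, with domain $H^2(\RE^3)$, is self-adjoint and non-positive in $L^2(\rho\,dx)$, see \cite[Section 3]{MP1}. Set
$$
N_z:=1_\Omega R_z1_\Omega^*\,,\qquad M_z:=1+az^2N_z\,.
$$
The operator called $M_z(\ve)$ in \cite{MP1} is our $M_{\ve z}$. For $\re z>0$ one has
\be\label{res}
\mathcal R(z):=(-\Delta+z^2\rho)^{-1}=R_z-az^2R_z1_\Omega^*M_z^{-1}1_\Omega R_z\,.
\ee
Since $N_z$ is compact and entire, \eqref{res} continues $\mathcal R(z)$ meromorphically to $\mathbb C$, as an operator from $L^2_{\rm comp}$ to $H^2_{\rm loc}$. The \emph{resonances} are the points where $M_z$ is not invertible. They lie in $\re z<0$; on the imaginary axis this follows from Rellich's lemma and unique continuation, see \cite[Chapter 8]{CK}. The life-time of a resonance $z$ is $1/|\re z|$.

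\subsection{Random shapes}
Let $\Omega_0$ be a non-empty bounded open set with $C^2$ boundary. Fix $R$ with $\overline\Omega_0\subset B_R$, and a real $\vartheta\in C_c^\infty(B_R)$ equal to $1$ near $\overline\Omega_0$. Let $(T_k)_{k\ge1}$ be the real trigonometric basis of the vector fields on the cube $(-R,R)^3$. Its elements are the coordinate vectors multiplied by $\cos(\pi m\cdot x/R)$ or $\sin(\pi m\cdot x/R)$, $m\in\mathbb Z^3$, listed by increasing $|m|$. Fix $p\ge2$ and set
$$
X_k:=\delta\,k^{-p}\,\vartheta\,T_k\,.
$$
Then $\|X_k\|_{C^m}\le C_m\delta k^{m/3-p}$, which is summable when $m<3(p-1)$. Let $\delta>0$ be any number such that $\sum_k\|X_k\|_{C^2}\le1/10$. For $\omega\in[-2,2]^{\mathbb N}$, the map $\Phi=\Phi_\omega$ in \eqref{Phi} is a $C^2$-diffeomorphism equal to the identity outside $B_R$. The bodies $\Omega=\Omega_\omega$ have uniformly $C^2$ boundaries. Probabilities refer to the uniform product measure on $[-1,1]^{\mathbb N}$.

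Let $X$ be a $C^2$ vector field supported in $\{\vartheta=1\}$. By Jackson's theorem on trigonometric approximation, for each $q\ge1$ there is $X'=\sum_{k\le q}x_kX_k$ with
\be\label{jack}
\|X-X'\|_{C^1}\le Cq^{-1/3}\|X\|_{C^2}\,,\qquad \sum_{k\le q}|x_k|\le Cq^{p+1}\|X\|_{C^2}\,.
\ee

\subsection{The enclosed body}
Put $B:=B_{4R}$ and consider the auxiliary problem
\be\label{closed}
-\Delta e_j=E_j\,\rho\,e_j\quad\text{in }B\,,\qquad e_j\in H^1_0(B)\,,\qquad E_1\le E_2\le\dots\,,
\ee
with $e_j$ real and orthonormal in $L^2(\rho\,dx)$. By the min-max principle and \eqref{ell},
$$
cj^{2/3}\le E_j\le Cj^{2/3}\,,\qquad \|e_j\|_{C^{1,1/2}(B_R)}\le Cj^{4/3}\,.
$$
We write $\hat e_j:=e_j\circ\Phi$.

\section{Spectral estimates}
This section contains all of the probabilistic argument. We may assume that $j$ is large, and we absorb constants into powers of $j$.

\begin{lemma}\label{gap}
There is $K_0$ such that, outside an event of probability $Cj^{-2}$, the following holds.
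\begin{itemize}
\item[$(P_j)$] If $E_j$ has a real normalized eigenfunction $e$ with $\max_{\partial\Omega}|e|\ge1/j$, then $E_j$ is \emph{isolated}, in the sense that $|E_{j\pm1}-E_j|\ge j^{-K_0}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $h:=j^{-K_0/2}$; the constants below do not depend on $K_0$. Fix $i\in\{j-1,j\}$. By Ky Fan's principle,
$$
\Sigma(\omega):=\sum_{m\le i}\frac1{E_m}=\max\sum_{m\le i}\int_B\rho\,v_m^2\,,
$$
where the maximum is over the systems which are orthonormal for $\int_B\nabla u\cdot\nabla v$. Let $\mathbf 1_k$ be the $k$-th coordinate vector in the space of parameters, and set
$$
I_k(v):=\int_{\partial\Omega}v^2\,(X_k\circ\Phi^{-1})\cdot\nu\,d\sigma\,.
$$
The function $\zeta\mapsto\int_{\Omega_{\omega+\zeta\mathbf 1_k}}v^2$ has derivative $I_k(v)$, computed at $\omega+\zeta\mathbf 1_k$. This derivative is Lipschitz in $\zeta$, with constant $C\|v\|^2_{C^1(B_R)}$. Hence
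\be\label{tay}
\int_{\Omega_{\omega+\zeta\mathbf 1_k}}v^2=\int_{\Omega_\omega}v^2+\zeta I_k(v)+O\big(\zeta^2\|v\|^2_{C^1(B_R)}\big)\,.
\ee
Use the functions $v_m=E_m^{-1/2}e_m$ of the body $\Omega_\omega$ as a trial system for the deformed body. By \eqref{tay}, $\Sigma$ is Lipschitz in $\omega_k$ with constant $j^C$, and, for a suitable $C_0$,
$$
D_k:=\Sigma(\omega+h\mathbf 1_k)+\Sigma(\omega-h\mathbf 1_k)-2\Sigma(\omega)+j^{C_0}h^2\ge0\,.
$$
The integral of the second difference over $\omega_k\in[-1,1]$ telescopes, and is at most $2h^2$ times the Lipschitz constant. Therefore
\be\label{ED}
\mathbb E\,D_k\le j^Ch^2\,.
\ee

Suppose that $(P_j)$ fails. Choose the eigenbasis with $e_j=e$, and choose $i$ so that $E_{i+1}-E_i<h^2$. Let $y\in\partial\Omega$ satisfy $|e(y)|\ge1/j$. The span of $v_i,v_{i+1}$ contains unit vectors $v_\pm$ with $|v_+(y)|\ge j^{-C}$ and $v_-(y)=0$. Then $v_+^2-v_-^2\ge j^{-C}$ on a ball of radius $j^{-C}$ around $y$. Let $Y$ be a non-negative bump function in this ball, multiplied by $\nu(y)$. We get
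$$
\int_{\partial\Omega}(v_+^2-v_-^2)\,Y\cdot\nu\,d\sigma\ge j^{-C}\|Y\circ\Phi\|_{C^2}\,.
$$
By \eqref{jack}, there is $k\le j^C$ with $|I_k(v_+)-I_k(v_-)|\ge j^{-C}$. Exchanging $v_\pm$ if needed, we may drop the absolute value.

Now use the trial system $v_1,\dots,v_{i-1},v_\pm$ at $\omega\pm h\mathbf 1_k$. Since $\int\rho v_\pm^2\ge E_i^{-1}-h^2$, we obtain
$$
D_k\ge ah\big(I_k(v_+)-I_k(v_-)\big)-j^Ch^2\ge hj^{-C}\,,
$$
provided that $K_0$ is large. By \eqref{ED} and Markov's inequality, the probability that this happens for some $k\le j^C$ and some $i$ is at most $j^Ch$. This is less than $j^{-2}$ for $K_0$ large.
\end{proof}

From now on $K_0$ is fixed and $r_j:=j^{-K_0-3}$. Vector fields are supported in $B_R$.

\begin{lemma}\label{hol}
Let $E_j$ be isolated at $\omega$. For real $X$ with $\|X\|_{C^1}<r_j$, let $E_j^X,e_j^X$ be the $j$-th eigenpair of the body $(\Phi+X)(\Omega_0)$. Then $|E^X_j-E_j|\le\frac12j^{-K_0}$. With a suitable choice of signs, the map
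$$
X\mapsto\hat e^X_j:=e_j^X\circ(\Phi+X)\in L^2(B)
$$
extends holomorphically to the complex ball $\|X\|_{C^1}<r_j$, and is bounded there by $C$.
\end{lemma}
\begin{proof}
Pull back by $\Phi+X$ the bilinear forms $\int\nabla u\cdot\nabla v$ and $\int\rho uv$. The resulting forms $\mathfrak a_X,\mathfrak b_X$ on $H^1_0(B)$ have coefficients which are rational in $D\Phi+DX$. So the operator $T_X$ defined by $\mathfrak a_X(T_Xu,v)=\mathfrak b_X(u,v)$ is holomorphic in $X$, and $\|T_X-T_0\|\le C\|X\|_{C^1}$ in the operator norm of $H^1_0(B)$. By min-max, $|E_j^X-E_j|\le CE_j\|X\|_{C^1}$ for real $X$.

The operator $T_0$ is self-adjoint for $\mathfrak a_0$. Its simple eigenvalue $1/E_j$ is at distance at least $cj^{-K_0-4/3}$ from the rest of its spectrum. Thus the Riesz projection $P_X$ is holomorphic for $\|X\|_{C^1}<r_j$, and $\|P_X-P_0\|\le1/j$. Since $\|\hat e_j\|_{H^1}\le Cj^{1/3}$, the function $\mathfrak b_X(P_X\hat e_j,P_X\hat e_j)^{-1/2}P_X\hat e_j$ is the required extension.
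\end{proof}

Let $O_1,O_2,\dots$ be the balls with rational center and radius whose closure lies in $B$.

\begin{lemma}\label{der}
For each $N\ge1$ there are $L_N,C_N$ such that, outside an event of probability $C_Nj^{-2}$, the following holds.
\begin{itemize}
\item[$(P_{j,N})$] If $E_j$ is isolated, $m\le N$ and $\|\hat e_j\|_{L^2(O_m)}\le j^{-L_N}$, then
$$
\|\partial_{\omega_{k_1}}\cdots\partial_{\omega_{k_i}}\hat e_j\|_{L^2(O_m)}\le j^{-N}\qquad\text{for all }i\le N,\quad k_1,\dots,k_i\le j^N.
$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $F$ be a derivative of $\hat e_j$ of order $i<N$, regarded as an element of $L^2(O_m)$. It is defined locally and up to sign. Freeze all parameters but $\omega_k$, and let $t,s\in(0,1]$. Consider the set $W$ of the values $\omega_k\in[-1,1]$ for which $E_j$ is isolated, $\|F\|\le t$ and $\|\partial_{\omega_k}F\|>s$.

By Lemma \ref{hol} and Cauchy's estimates, $\|\partial^2_{\omega_k}F\|\le\Lambda$ within distance $r_j/2$ of $W$, where $\Lambda\ge1/r_j$ is a power of $j$ depending only on $N$. Divide $[-1,1]$ into at most $5\Lambda/s$ intervals of length at most $s/(2\Lambda)$. Suppose that one of them meets $W$ at a point $\zeta$. On that interval, the component of $F$ in the direction $\partial_{\omega_k}F(\zeta)$ has derivative at least $s/2$. So $W$ occupies a portion of measure at most $4t/s$ of the interval. Hence $W$ has probability at most $10\Lambda t/s^2$.

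Define $t_N:=j^{-N}$ and $t_i:=t_{i+1}^2\Lambda^{-1}j^{-N^2-2}$, and write $t_0=j^{-L_N}$. Apply the previous bound with $t=t_i$ and $s=t_{i+1}$. There are at most $N^2j^{N^2}$ choices of $m,i,k_1,\dots,k_{i+1}$. Outside the union of the corresponding events, induction on $i$ shows that the derivatives of order $i$ are bounded by $t_i$.
\end{proof}

We call $\omega$ \emph{$(N,r)$-regular} if $(P_j)$ and $(P_{j,N'})$ hold for all $j\ge r$ and all $N'\le N$. By Lemmata \ref{gap} and \ref{der},
\be\label{prob}
\omega\text{ is $(N,r)$-regular outside an event of probability }C_N/r\,.
\ee

\section{Operator estimates}
This section is deterministic and is devoted to the following result.

\begin{proposition}\label{main}
There is $N$ such that $\|M_{-i\lambda}^{-1}\|\le\lambda^N$ whenever $\lambda\ge N$ and $\omega$ is $(N,\lambda)$-regular.
\end{proposition}

Suppose that this is false. Then there are $\lambda_n\ge n$ and $(n,\lambda_n)$-regular parameters $\omega^{(n)}$ such that $\|M_{-i\lambda_n}^{-1}\|>\lambda_n^n$ for the body $\Omega_{\omega^{(n)}}$. Passing to a subsequence, we may assume that the maps $\Phi_{\omega^{(n)}}$ converge in $C^2$ to a map $\Phi_\infty$. Put $\Omega_\infty:=\Phi_\infty(\Omega_0)$. We omit the index $n$ and always take it large.

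\begin{lemma}\label{mode}
There is $j=j_n$ such that $E_j$ is isolated, $E_j-\lambda^2$ is negligible, and $e_j$ is negligible in $L^2(B\backslash B_{3R})$.
\end{lemma}
\begin{proof}
Choose $h\in L^2(\Omega)$ with $\|h\|=1$ and $M_{-i\lambda}h$ negligible. Put $u:=a\lambda^2R_{-i\lambda}1_\Omega^*h$. Then $u=h-M_{-i\lambda}h$ in $\Omega$, and $(-\Delta-\lambda^2\rho)u=a\lambda^21_\Omega^*M_{-i\lambda}h$ is negligible. With $\widehat h(\xi):=\int_\Omega e^{-i\xi\cdot y}h(y)\,dy$, the quantity
$$
\im\int_\Omega\bar h\,M_{-i\lambda}h=-\frac{a\lambda^3}{16\pi^2}\int_{S^2}|\widehat h(\lambda\theta)|^2d\theta
$$
is negligible as well. For $2R\le|x|\le4R$, apply Lemma \ref{fund} with $\bn=x/|x|$. It gives $|u(x)|\le C\lambda^3\|\widehat h(\lambda\,\cdot)\|_{L^2(S^2)}$, up to a negligible term. So $u$ is negligible in this shell, and $\nabla u$ is negligible in its interior by \eqref{ell}.

After cutting off and normalizing, we obtain $u\in H^2$, supported in $B_{3R}$, with $\|u\|_\rho=1$ and with $f:=(-\Delta-\lambda^2\rho)u$ negligible in $L^2$. The identity \eqref{rellich} gives $a\int_{\partial\Omega}(x\cdot\nu)|u|^2=2+o(1)$. Hence $\max_{\partial\Omega}|u|\ge c$.

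Let $\Pi$ be the spectral projection of \eqref{closed} on $|E-\lambda^2|\le\|f\|^{1/2}+e^{-\lambda}$. Then $u-\Pi u$ is negligible in $L^2$, hence in $H^2(B)$ by the equation, hence uniformly. The rank of $\Pi$ is at most $C\lambda^3$. By the Cauchy--Schwarz inequality, one of the eigenfunctions $e_j$ in its range satisfies $\max_{\partial\Omega}|e_j|\ge c\lambda^{-3/2}$. Since $j$ is comparable to $\lambda^3$, property $(P_j)$ applies and $E_j$ is isolated. So $\Pi$ has rank one, and $e_j$ is a bounded multiple of $u$ up to a negligible term.
\end{proof}

We write $e:=e_j$, $E:=E_j$, and redefine $\lambda:=E^{1/2}$. This does not change the meaning of ``tempered'' and ``negligible''. Let $Z$ be the open set of the points of $B$ having a neighborhood on which $e$ is negligible in $L^2$. The set $B\backslash Z$ is compact, non-empty and contained in $\overline B_{3R}$. We keep $Z$ fixed when passing to further subsequences. A ball $O=O_m$ is called \emph{admissible} if $\Phi_\infty(\overline O)\subset Z\backslash\partial\Omega_\infty$.

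For real $E'$ with $|E'-E|\le\frac12j^{-K_0}$, define the reduced resolvent
$$
G(E')f:=\sum_{i\ne j}\frac{e_i}{E_i-E'}\int_Be_if\,,\qquad G:=G(E)\,.
$$
It is real and self-adjoint in the unweighted space $L^2(B)$. Its norm from $L^2(B)$ to $H^2(B)\subset L^\infty(B)$ is tempered, and so is its Lipschitz constant with respect to $E'$. For $u\in H^2(B)\cap H^1_0(B)$ and $f\in L^2(B)$,
\be\label{red}
G(E')(-\Delta-E'\rho)u=u-e\int_B\rho eu\,,\qquad(-\Delta-E'\rho)G(E')f=f-\rho e\int_Bef\,.
\ee

\begin{lemma}\label{stab}
Let $O$ be admissible. Let $X=X^{(n)}$ be real vector fields supported in $\{\vartheta=1\}$, tempered in $C^2$, with $\|X\|_{C^1}\le r_j/j$. Then $\hat e_j^X$ is negligible in $L^2(O)$.
\end{lemma}
\begin{proof}
Fix $m\ge1$. By \eqref{jack}, there is $X'=\sum_{k\le q}x_kX_k$ with $\|X-X'\|_{C^1}\le r_jj^{-m}$, and with $q$ and $\sum|x_k|$ tempered. By Lemma \ref{hol}, $\hat e_j^X$ differs by $O(j^{-m})$ in $L^2(B)$ from $\hat e_j^{X'}$. The latter differs by $O(j^{-m-1})$ from its Taylor polynomial of degree $m$ in $X'$.

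Now $\hat e_j$ is negligible in $L^2(O)$. For each fixed $N$, property $(P_{j,N})$ holds for large $n$. So all derivatives of $\hat e_j$ of order at most $m$, in the variables $\omega_1,\dots,\omega_q$, are uniformly negligible in $L^2(O)$. The Taylor polynomial is therefore negligible there. Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{jets}
Let $O$ be admissible, let $f$ be real, tempered in $L^2$ and supported in $\Phi(O)$, and put $w:=Gf$. Then $\sup_{\partial\Omega}\min\{[e],[w]\}$ is negligible.
\end{lemma}
\begin{proof}
Otherwise, along a subsequence, there are points $y\in\partial\Omega$ with $[e](y)\ge\lambda^{-C}$ and $[w](y)\ge\lambda^{-C}$. Take coordinates centered at $y$ with $\nu(y)=(0,0,1)$. Let $\ell:=\lambda^{-m}$, where $m$ will be chosen large; the exponents $C$ below do not depend on $m$.

Let $P_1,P_2$ be the first order Taylor polynomials of $e,w$ at $y$, and let $m_i:=\sup_{B_\ell}|P_i|$. Then $m_i\ge\ell\lambda^{-C}$. The quadratic polynomial $Q(\xi):=(P_1P_2)(\ell\xi)$ satisfies $\sup_{B_1}|Q|\ge cm_1m_2$.

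Write $Q=\sum_{i=0}^2Q_i(\xi')\xi_3^i$. For $\beta\in C_c^\infty(D(0,\frac12))$,
$$
\mathcal I(\zeta,\beta):=\int_{\RE^2}\int_0^{\zeta\beta(\xi')}Q\,d\xi_3\,d\xi'=\sum_{i=0}^2\frac{\zeta^{i+1}}{i+1}\int_{\RE^2}\beta^{i+1}Q_i\,.
$$
If $Q\neq0$, some coefficient is non-zero for a suitable $\beta$. By compactness, a fixed finite family of functions $\beta$ serves for all quadratic polynomials. Hence, with $\eta:=r_j/j^2$, there are $\beta$ in this family and $|\zeta|\le\eta$ such that
\be\label{low}
|\mathcal I(\zeta,\beta)|\ge c\,\eta^3m_1m_2\,.
\ee

Fix $\beta_0\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put
$$
Y(x):=\zeta\ell\,\beta(x'/\ell)\,\beta_0(x_3/\ell)\,\nu(y)\,,\qquad X:=Y\circ\Phi\,.
$$
Lemma \ref{stab} applies to $X$. Denote by primes the objects associated with the deformed body $\Omega'=(\mathrm{id}+Y)(\Omega)$. Since $X=0$ on $O$, the eigenfunction $e'$ is negligible in $L^2(\Phi(O))$. Moreover, $\rho'-\rho$ is supported in $B_\ell$, and $(-\Delta-E'\rho)e'=E'(\rho'-\rho)e'$. With $\gamma:=\int\rho ee'$, this gives, by \eqref{red},
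\be\label{pert}
e'=\gamma e+E'G(E')\big((\rho'-\rho)e'\big)\,,\qquad(E-E')\gamma=E'\int(\rho'-\rho)ee'\,.
\ee
We have $\|\rho'-\rho\|\le C\ell^{3/2}$, and $e'$ is tempered in $L^\infty$. So $\|e'-\gamma e\|_{L^\infty}\le\lambda^C\ell^{3/2}$. Choose the sign of $e'$ so that $\gamma\ge0$. Then $\gamma=1+O(\lambda^C\ell^{3/2})$ and $|E'-E|\le\lambda^C\ell^3$. By \eqref{ell}, $e$ and $w$ are tempered in $C^{1,1/2}$ near $\partial\Omega$. It follows that, on $B_\ell$,
$$
|e'-P_1|\le\lambda^C\ell^{1/2}m_1\,,\qquad|G(E')f-P_2|\le\lambda^C\ell^{1/2}m_2\,.
$$

Multiply the first identity in \eqref{pert} by $f$ and integrate. Since $\int fe$ and $\int fe'$ are negligible, so is
$$
\mathcal J:=\int(\chi_{\Omega'}-\chi_\Omega)\,e'\,G(E')f\,.
$$
In $B_\ell$, $\partial\Omega$ is a graph $x_3=g(x')$ with $g=O(\ell^2)$, and $\partial\Omega'$ is the graph of $g+\zeta\ell\beta(\cdot/\ell)$. Therefore $\mathcal J=\ell^3\big(\mathcal I(\zeta,\beta)+O(\lambda^C\ell^{1/2}m_1m_2)\big)$. For $m$ large, \eqref{low} gives $|\mathcal J|\ge c\,\ell^3\eta^3m_1m_2$, which is not negligible.
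\end{proof}

\begin{lemma}\label{beam}
Let $x_*\in\partial\Omega_\infty$ and let $\bn$ be one of the two unit normals to $\partial\Omega_\infty$ at $x_*$. Suppose that $x_*+d\bn\in Z$ for all small $d>0$. Then there is $r>0$ such that $[e]$ is uniformly negligible on $\partial\Omega\cap B(x_*,r)$.
\end{lemma}
\begin{proof}
For $y\in\partial\Omega\cap B(x_*,r)$, take coordinates centered at $y$ with third axis $\bn$, and consider the cone
$$
\mathcal C:=\{x:\ |x'|\le2\sigma x_3\,,\ 0<x_3\le d(1+\sigma)\}\,.
$$
Choose $d$ small, then an admissible ball $O$ containing $\Phi_\infty^{-1}(x_*+d\bn)$, and then $\sigma\le1/4$ and $r$ small. In this way, for all such $y$, the cone $\mathcal C$ lies in $B\backslash\partial\Omega$, and its cap $\mathcal C\cap\{x_3\ge d\}$ lies in $\Phi(O)$. On $\mathcal C$, the function $\kappa:=\lambda\rho^{1/2}$ is constant.

If the lemma is false, then along a subsequence we can choose $y$ with $[e](y)\ge\lambda^{-C}$. We construct $f$, supported in the cap, which contradicts Lemma \ref{jets}.

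Let $\tau_0:=N_0\log\lambda$, where $N_0$ will be chosen large. For $x_3>0$ set
$$
b(x):=e^{-\tau_0}\,\frac{e^{i\mathsf r}}{\mathsf r}\,,\qquad\mathsf r:=\big(\kappa^2|x'|^2+(\kappa x_3-i\tau_0)^2\big)^{1/2}=:\tau_0(\xi-i\eta)\,,\quad\xi>0\,.
$$
This is a complex translate of a spherical wave, so $(\Delta+\kappa^2)b=0$. Squaring $\mathsf r$ gives
$$
\xi\eta=\frac{\kappa x_3}{\tau_0}\,,\qquad\frac{|x'|^2}{x_3^2}=(1+\xi^{-2})(\eta^{-2}-1)\,,\qquad|b|=\frac{e^{-\tau_0(1-\eta)}}{|\mathsf r|}\,.
$$
Thus $0<\eta\le1$. Where $\kappa x_3\ge\tau_0$, we have $\xi\ge1$, $|b|\le1$ and $|\nabla b|\le C\kappa|b|$. If also $|x'|\ge\sigma x_3$, then $\eta^{-2}\ge1+\sigma^2/2$, and so $|b|\le\lambda^{-cN_0}$ with $c=c(\sigma)>0$. On the cap, $\partial_3b/b=i\kappa(x_3/|x|+o(1))$, and $|b|\ge c/\kappa$ for $|x'|\le\tau_0^{-1/2}$.

Let $u:=\chi_0\chi_1\chi_2\,b$, with the following smooth monotone cut-offs:
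\begin{itemize}
\item $\chi_0$ is a function of $|x'|/x_3$, going from $1$ to $0$ on $[\sigma,2\sigma]$;
\item $\chi_1$ is a function of $\kappa x_3/\tau_0$, going from $0$ to $1$ on $[1,2]$;
\item $\chi_2$ is a function of $x_3$, going from $1$ to $0$ on $[d,d(1+\sigma)]$.
\end{itemize}
Then $(-\Delta-E\rho)u=f_1+f_2+f_3$, where $f_3$ collects the terms with derivatives of $\chi_0$, and
$$
f_i:=-\chi_0\big(2\,\partial_3\chi_i\,\partial_3b+b\,\partial_3^2\chi_i\big)\,,\qquad i=1,2\,.
$$
The function $f_1$ is supported in $B(y,s)$, with $s:=3\tau_0/\kappa$, and $f_2$ is supported in the cap. We have $\|f_1\|+\|f_2\|\le\lambda^C$ and $\|f_3\|\le\lambda^{C-cN_0}$, with $C$ independent of $N_0$. The flux of the beam through the cap satisfies
\be\label{flux}
\Big|\im\int\bar f_2\,u\Big|=\Big|\int\chi_0^2\,\partial_3(\chi_2^2)\,\im(\bar b\,\partial_3b)\Big|\ge\frac c{\kappa\tau_0}\ge\lambda^{-2}\,.
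\ee

By \eqref{red}, $Gf_1+Gf_2+Gf_3=u-e\int\rho eu$. Multiply by $\bar f_2$, integrate, and take imaginary parts. The term $\int\bar f_2Gf_2$ is real, by self-adjointness, and so it disappears. The integral $\int\bar f_2e$ is negligible. The term $\int\bar f_2Gf_3$ is $O(\lambda^{-3})$ if $N_0$ is large. So \eqref{flux} gives $|\int f_1\,G\bar f_2|\ge\frac12\lambda^{-2}$. Hence, for $f=\re f_2$ or $f=\im f_2$, the function $w:=Gf$ satisfies
$$
\sup_{B(y,s)}|w|\ge\lambda^{-C}\,.
$$
By \eqref{ell}, the same lower bound holds for $e$.

Rescale $B(y,s)$ to the unit ball, and rotate so that $\nu(y)$ is the third axis. The boundary becomes a graph with $C^2$-norm $O(s)$ over $D(0,30)$. The rescaled $e$ and $w$ satisfy the hypotheses of Lemma \ref{ucp}, with $\tau=s\lambda$; for $w$, the right-hand side in \eqref{red} is negligible near $y$. By Lemma \ref{jets}, $D(0,1)$ is the union of two measurable sets, over which $[e]$ and $[w]$, respectively, are uniformly negligible. By Lemma \ref{ucp}, the measures of both sets tend to zero. This is a contradiction.
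\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $x_*$ be a point of $B\backslash Z$ of maximal norm. We show that $x_*\in Z$, which is absurd.

There is $r\in(0,R)$ such that $[e]$ is negligible on $\partial\Omega\cap B(x_*,r)$. If $x_*\notin\partial\Omega_\infty$, this set is empty for small $r$. Otherwise, apply Lemma \ref{beam} to a normal $\bn$ with $\bn\cdot x_*\ge0$.

Let $v$ be either $\chi_\Omega e$ or $(1-\chi_\Omega)e$, and let $\kappa^2$ be $(1+a)E$ or $E$, accordingly. By Green's formula, $(\Delta+\kappa^2)v$ is negligible in $H^{-2}(B(x_*,r))$. Take $\chi\in C_c^\infty(B(x_*,r))$ equal to $1$ on $B(x_*,r/2)$. Let $\mathcal E$ be as in Lemma \ref{fund}, with $\sigma$ small and with $\bn=x_*/|x_*|$, or any $\bn$ if $x_*=0$. Then
$$
\chi v=\mathcal E*\big(-\chi(\Delta+\kappa^2)v-2\operatorname{div}(v\nabla\chi)+v\Delta\chi\big)\,.
$$
Convolution with $\mathcal E$ is tempered from $H^{-2}_{\rm comp}$ to $L^2_{\rm loc}$, so the first term gives a negligible contribution.

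The other two terms are supported in the shell $r/2\le|y-x_*|\le r$. If $|y|\le|x_*|$, then $2x_*\cdot(x_*-y)\ge|x_*-y|^2$. So, for small $c>0$, the part of the shell where $(x_*-y)\cdot\bn\le c$ is a compact subset of $\{|y|>|x_*|\}\cap B\subset Z$. There $v$ is negligible. For $y$ in the rest of the shell, $\mathcal E(x-y)$ and its gradient are negligible when $x$ is close to $x_*$. Hence $v$ is negligible in a neighborhood of $x_*$. This holds for both choices of $v$, and so $x_*\in Z$.
\end{proof}

\section{Resonances and asymptotic dynamics}
In the following statements, $\Omega=\Omega_\omega$ is the random body of Section 3.

\begin{theorem}\label{T1}
There are deterministic constants $K$ and $C$ such that, for every $r\ge1$, with probability at least $1-C/r$,
$$
\|M_{i\lambda}^{-1}\|\le|\lambda|^K\qquad\text{for all real $\lambda$ with }|\lambda|\ge r\,.
$$
In particular, almost surely, $\sup_{\lambda\in\RE}\langle\lambda\rangle^{-K}\|M_{i\lambda}^{-1}\|<\infty$.
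\end{theorem}
\begin{proof}
Let $K$ be the number $N$ of Proposition \ref{main}. We may assume that $r\ge K$. A $(K,r)$-regular parameter is $(K,\lambda)$-regular for every $\lambda\ge r$. So the first claim follows from Proposition \ref{main} and \eqref{prob}, since $M_{i\lambda}$ and $M_{-i\lambda}$ are complex conjugate. The second claim follows because $M_{i\lambda}^{-1}$ is continuous in $\lambda\in\RE$.
\end{proof}

\begin{theorem}\label{T2}
For almost every $\omega$ there is $c>0$ such that all resonances satisfy
$$
\re z<-c\,\langle z\rangle^{-K-2}\,.
$$
Moreover, for every $R'>0$ there is $C$, depending on $\omega$ and $R'$, such that
$$
\|\mathcal R(z)\|_{L^2(B_{R'})\to H^1(B_{R'})}\le C\langle z\rangle^{K+3}\qquad\text{whenever}\quad|\re z|\le c\,\langle z\rangle^{-K-2}\,.
$$
\end{theorem}
\begin{proof}
In the strip $|\re z|\le1$, the kernel of $R_z$ gives $\|\partial_zM_z\|\le C\langle z\rangle^2$. By Theorem \ref{T1} and a Neumann series, $M_z$ is invertible for $|\re z|\le c\langle z\rangle^{-K-2}$, with $\|M_z^{-1}\|\le C\langle z\rangle^K$. In the same strip, the norm of $R_z$ between bounded sets is $O(1)$ from $L^2$ to $L^2$, and $O(\langle z\rangle)$ from $L^2$ to $H^1$. The bound now follows from \eqref{res}.
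\end{proof}

\begin{theorem}\label{T3}
For almost every $\omega$, the following holds for all $R',s>0$. If $u$ solves \eqref{we} with data $u(0)=\phi$, $\partial_tu(0)=\psi$ supported in $B_{R'}$, then, for $t\ge1$,
$$
\|\nabla u(t)\|_{L^2(B_{R'})}+\|\partial_tu(t)\|_{L^2(B_{R'})}\le C\,t^{-\frac s{2K+6}}\Big(\|(1-A)^{\frac{s+1}2}\phi\|_\rho+\|(1-A)^{\frac s2}\psi\|_\rho\Big)\,,
$$
where $C$ depends on $\omega,R',s$. In particular, if $\phi,\psi\in C_c^\infty(\RE^3\backslash\overline\Omega)$, the local energy is $O(t^{-m})$ for every $m$.
\end{theorem}
\begin{proof}
Put $K':=K+3$ and $\mu:=t^{1/(2K')}$. Let $\beta\in C_c^\infty(\RE;[0,1])$ be even and equal to $1$ on $[-1,1]$, and split
$$
u=u_{\rm low}+u_{\rm high}\,,\qquad u_{\rm low}:=\beta\big((-A)^{1/2}/\mu\big)u\,.
$$
By the spectral theorem, the energy norm of $u_{\rm high}$ is at most $C\mu^{-s}$ times the norm of the data in the statement. By Stone's formula, in $B_{R'}$,
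$$
u_{\rm low}(t)=\frac1{2\pi}\int_\RE e^{it\lambda}\beta(\lambda/\mu)\big(\mathcal R(i\lambda)-\mathcal R(-i\lambda)\big)\rho\,(\psi+i\lambda\phi)\,d\lambda\,.
$$
The same formula, with an extra factor $i\lambda$, represents the low frequency part of $\partial_tu$. By Theorem \ref{T2} and Cauchy's estimates, the $m$-th derivative of $\lambda\mapsto\mathcal R(\pm i\lambda)$ is $O(\langle\lambda\rangle^{K'(m+1)})$ from $L^2(B_{R'})$ to $H^1(B_{R'})$. After $m$ integrations by parts, the local energy norm of $u_{\rm low}(t)$ is bounded by
$$
C\,t^{-m}\mu^{K'(m+1)+3}\big(\|\phi\|+\|\psi\|\big)\le C\,t^{1-m/2}\big(\|\phi\|+\|\psi\|\big)\,.
$$
It suffices to take $m$ large. Finally, $C_c^\infty(\RE^3\backslash\overline\Omega)$ lies in the domain of every power of $A$.
\end{proof}

\section{Appendix. Auxiliary results}
The first lemma provides a fundamental solution which is negligible in a prescribed cone.

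\begin{lemma}\label{fund}
Let $|\bn|=1$ and $0<\sigma<1$. Let $\beta\in C^\infty(\RE;[0,1])$ vanish on $(-\infty,0]$ and equal $1$ on $[\sigma/4,\infty)$. Then
$$
\mathcal E(x):=\frac{e^{i\kappa|x|}}{4\pi|x|}-\frac{i\kappa}{8\pi^2}\int_{S^2}\beta(\theta\cdot\bn)\,e^{i\kappa\theta\cdot x}\,d\theta
$$
is a fundamental solution of $-\Delta-\kappa^2$. For every $m$, one has $[\mathcal E](x)=O(\kappa^{-m})$ as $\kappa\to\infty$, uniformly in $\bn$ and in $x$ with $\sigma\le|x|\le1/\sigma$ and $x\cdot\bn\ge\sigma|x|$.
\end{lemma}
\begin{proof}
The subtracted term solves the homogeneous equation. Suppose that $x\cdot\bn\ge\sigma|x|/2$. In polar coordinates with axis $x/|x|$, this term equals
$$
\frac{i\kappa}{4\pi}\int_{-1}^1\bar\beta(s)e^{i\kappa|x|s}\,ds\,,
$$
where $\bar\beta(s)$ is the mean of $\beta(\theta\cdot\bn)$ over a circle of latitude. The function $\bar\beta$ is smooth, equals $1$ near $s=1$, and vanishes near $s=-1$. Repeated integration by parts gives $e^{i\kappa|x|}/(4\pi|x|)+O(\kappa^{-m})$. The gradient is estimated by \eqref{ell}.
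\end{proof}

\begin{lemma}\label{solv}
Let $u\in H^2$ have compact support, let $\kappa\ge1$ and put $f:=(-\Delta-\kappa^2\rho)u$. For every $x_0$,
\be\label{rellich}
\re\int\bar f\,\big(2(x-x_0)\cdot\nabla u+u\big)=\kappa^2\Big(2\|u\|_\rho^2-a\int_{\partial\Omega}(x-x_0)\cdot\nu\,|u|^2\,d\sigma\Big)\,.
\ee
Suppose that $x_0\in B_{30}$ and $(x-x_0)\cdot\nu\le0$ on $\partial\Omega\cap B_{30}$. Then, for each real $F\in L^2(B_{30})$, there is a real solution of $(\Delta+\kappa^2\rho)v=F$ in $B_{30}$ with $\|v\|\le C\|F\|$.
\end{lemma}
\begin{proof}
The identity is Rellich's. On integrating by parts, the terms coming from $\Delta u$ cancel, and
$$
\int\rho\,(x-x_0)\cdot\nabla|u|^2=-3\|u\|_\rho^2+a\int_{\partial\Omega}(x-x_0)\cdot\nu\,|u|^2\,d\sigma\,.
$$
Under the sign condition, combine \eqref{rellich} with $\|\nabla u\|^2\le\kappa^2\|u\|_\rho^2+\|f\|\|u\|$. This gives $\|u\|\le C\|f\|$ for all $u\in C_c^\infty(B_{30})$. The Hahn--Banach theorem then yields $v$.
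\end{proof}

We also need the propagation of smallness for analytic functions \cite{Ve}, in the form given in \cite[Theorem 4]{AEWZ}. Let $h$ be real-analytic on a ball of radius $2t$ in $\RE^d$, with $|\partial^\alpha h|\le M|\alpha|!\,(C_0/t)^{|\alpha|}$ there. Let $F$ be a measurable subset of the concentric ball $U$ of radius $t$, with $|F|\ge\delta_0|U|$. Then
\be\label{AP}
\sup_U|h|\le C\big(\sup_F|h|\big)^\theta M^{1-\theta}\,,
\ee
where $C$ and $\theta\in(0,1)$ depend only on $d$, $C_0$ and $\delta_0$.

In the last lemma, all objects depend on $n$, and $\lambda=\lambda_n\to\infty$.

\begin{lemma}\label{ucp}
Let $c\log\lambda\le\tau\le C\log\lambda$. Let $\Gamma$ be the graph of a function $g$ with $\|g\|_{C^2(D(0,30))}\le\lambda^{-1/2}$. Let $\rho=1+a$ below $\Gamma$ and $\rho=1$ above it. Let $v$ be real and tempered in $L^\infty(B_{30})$. Suppose that $(\Delta+\tau^2\rho)v$ is negligible in $L^\infty(B_{30})$, and that $\sup_{B_1}|v|\ge\lambda^{-C}$. If $F\subset D(0,1)$ is measurable and $\sup_{x'\in F}[v](x',g(x'))$ is negligible, then $|F|\to0$.
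\end{lemma}
\begin{proof}
Apply Lemma \ref{solv} with $x_0=(0,0,1)$, and then \eqref{ell}. After subtracting a function which is negligible in $C^1(B_{20})$, we may assume that $(\Delta+\tau^2\rho)v=0$ in $B_{20}$. For $x\in D(0,1)\times\{0\}$ and $t>0$ set
$$
S(x,t):=\sup_{B(x,t)}|v|\,,\qquad J(x,t):=\sup_{\Gamma\cap B(x,t)}[v]\,.
$$
In the estimates below, $x$ and $t\le1$ are fixed as $n\to\infty$, and the exponents $C$ do not depend on them. Powers of $\tau$, and constants depending on $t$, are absorbed into factors $\lambda^{o(1)}$.

\smallskip\noindent\emph{Step 1: doubling.} We claim that
\be\label{doub}
S(x,2t)\le\lambda^CS(x,t)\,.
\ee
Move the origin to $x-(0,0,\lambda^{-1/4})$, and call $y$ the new variable. The upward normal of $\Gamma$ satisfies $y\cdot\nu\ge0$. Thus, with $V:=\tau^2\rho$, the measure $y\cdot\nabla V$ is non-positive. For $0<r\le16$ let $\mu:=(r^2-|y|^2)_+$ and
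$$
H(r):=\int v^2\mu^\tau\,,\qquad I(r):=\int\big(|\nabla v|^2-Vv^2\big)\mu^{\tau+1}=2(\tau+1)\int v\,(y\cdot\nabla v)\,\mu^\tau\,.
$$
By unique continuation, $H>0$. Differentiating and integrating by parts, we find
\begin{align*}
rH'&=(2\tau+3)H+\frac I{\tau+1}\,,\\
rI'&=(2\tau+3)I+4(\tau+1)\int(y\cdot\nabla v)^2\mu^\tau-\int(2V+y\cdot\nabla V)\,v^2\mu^{\tau+1}\,.
\end{align*}
By the Cauchy--Schwarz inequality, $r(I/H)'\ge-2(1+a)\tau^2r^2$. Hence $\log H(r)+(1+a)\tau r^2$ is a convex function of $\log r$. The hypotheses and \eqref{ell} give $H(16)\le\lambda^C$ and $H(8)\ge\lambda^{-C}$. By convexity, $H(8t)\le\lambda^CH(t/2)$. Moreover,
$$
\Big(\frac34\Big)^{\!\tau}\|v\|^2_{L^2(|y|<r/2)}\le r^{-2\tau}H(r)\le\|v\|^2_{L^2(|y|<r)}\,.
$$
Together with \eqref{ell}, this proves \eqref{doub}. In particular, each $S(x,t)$ is bounded below by a negative power of $\lambda$.

\smallskip\noindent\emph{Step 2: Cauchy data on a full patch.} We claim that, for a fixed $\theta\in(0,1)$,
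\be\label{cauchy}
S(x,t)\le\lambda^{Ct+o(1)}J(x,3t)^\theta\,S(x,4t)^{1-\theta}\,.
\ee
Let $\tilde v$ be equal to $v$ on one side of $\Gamma$ and to $0$ on the other. Let $\kappa^2$ be the value of $\tau^2\rho$ on the first side. In $B(x,3t)$, $(\Delta+\kappa^2)\tilde v$ is the sum of a single layer and a double layer, with densities bounded by $J:=J(x,3t)$. Their potentials, formed with the kernel $\cos(\kappa|x|)/(4\pi|x|)$, are bounded by $C\tau J$.

Removing these potentials from $\tilde v$ leaves a solution $h$ of $(\Delta+\kappa^2)h=0$ in $B(x,3t)$. It is bounded by $C\tau J$ on the second side. By \eqref{ell}, $J\le\lambda^{o(1)}S(x,4t)$, so $|h|\le\lambda^{o(1)}S(x,4t)$ everywhere. The function $h(x)e^{\kappa x_4}$ is harmonic in four variables. Therefore $h$ satisfies the hypothesis of \eqref{AP} on $B(x,2t)$, with $M=\lambda^{Ct+o(1)}S(x,4t)$. Applying \eqref{AP} to the second side, and then exchanging the sides, we obtain \eqref{cauchy}.

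\smallskip\noindent\emph{Step 3: Cauchy data on a part of a patch.} For each $\delta_0>0$ there is $c_0>0$, independent of $x$ and $t$, with the following property. If $|F\cap D(x',t)|\ge\delta_0|D(x',t)|$ for large $n$, then
\be\label{gain}
S(x,t/4)\le\lambda^{Ct-c_0}S(x,4t)\,.
\ee
To see this, write $S:=S(x,4t)$, and let $\rho^\flat$ be the coefficient corresponding to the flat interface $x_3=0$. Since $\rho^\flat-\rho$ is supported in $|x_3|\le\lambda^{-1/2}$,
$$
\|(\Delta+\tau^2\rho^\flat)v\|_{L^6(B(x,4t))}\le\lambda^{-1/12+o(1)}S\,.
$$
By Lemma \ref{solv} and \eqref{ell}, there is a solution of $(\Delta+\tau^2\rho^\flat)v^\flat=0$ in $B(x,4t)$ with $\|v-v^\flat\|_{C^1}\le\lambda^{-1/12+o(1)}S$.

The derivatives of $v^\flat$ with respect to $x'$ solve the same equation. Apply Caccioppoli's inequality $|\alpha|$ times, on radii decreasing by $t/|\alpha|$, and then \eqref{ell}. This gives
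$$
\|\partial_{x'}^\alpha v^\flat\|_{C^1(B(x,2t))}\le\lambda^{o(1)}\big(C|\alpha|/t+C\tau\big)^{|\alpha|}S\le\lambda^{Ct+o(1)}S\,|\alpha|!\,(C/t)^{|\alpha|}\,.
$$
So \eqref{AP} applies to the restrictions of $v^\flat$ and $\nabla v^\flat$ to the plane $x_3=0$.

By \eqref{ell}, the values of $v$ and $\nabla v$ at $(y',0)$ and at $(y',g(y'))$ differ by at most $\lambda^{-1/4+o(1)}S$. Also, negligible quantities are eventually smaller than $S/\lambda$, by Step 1. Hence $[v^\flat](y',0)\le\lambda^{-1/12+o(1)}S$ for $y'\in F\cap D(x',t)$. By \eqref{AP}, and returning from $v^\flat$ to $v$,
$$
J(x,t)\le\lambda^{Ct-c_1+o(1)}S\,,\qquad c_1=c_1(\delta_0)>0\,.
$$
Inserting this into \eqref{cauchy}, with $t/4$ in place of $t$, proves \eqref{gain}.

\smallskip\noindent\emph{Step 4: conclusion.} Suppose that $|F|\not\to0$. Along a subsequence, $\chi_F$ converges weakly in $L^2$ to some $\beta\not\equiv0$. Let $x'\in D(0,1)$ be a Lebesgue point of $\beta$ with $\beta(x')=2\delta_0>0$, and put $x:=(x',0)$. By \eqref{doub} and \eqref{cauchy}, there is $C_1$, independent of $t\le1/4$, such that
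\be\label{point}
J(x,3t)\ge\lambda^{-C_1}S(x,8t)\,.
\ee

Fix an integer $m>2C_1/c_0$. Next, choose $t$ so small that $Ct<c_0/2$ in \eqref{gain}, that $D(x',4t)\subset D(0,1)$, and that the mean of $\beta$ exceeds $\delta_0$ on every disc $D(y',16^{-i}t)$ with $|y'-x'|\le3t$ and $0\le i<m$. The last condition can be met because $x'$ is a Lebesgue point.

Let $y_n\in\Gamma\cap B(x,3t)$ satisfy $[v](y_n)\ge\frac12J(x,3t)$. Along a subsequence, $y_n$ converges to a point $y=(y',0)$. Apply \eqref{gain} at $y$, with the radii $16^{-i}t$ for $0\le i<m$. This gives
$$
S(y,4\cdot16^{-m}t)\le\lambda^{-mc_0/2}S(y,4t)\le\lambda^{-mc_0/2}S(x,8t)\,.
$$
By \eqref{ell}, $[v](y_n)\le\lambda^{-mc_0/2+o(1)}S(x,8t)$. This contradicts \eqref{point}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang, C. Zhang: Observability inequalities and measurable sets. \emph{J. Eur. Math. Soc.} 16 (2014).
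\bibitem{Be} M. Bellassoued: Carleman estimates and distribution of resonances for the transparent obstacle and application to the stabilization. \emph{Asymptot. Anal.} 35 (2003).
\bibitem{Bu} N. Burq: D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel. \emph{Acta Math.} 180 (1998).
\bibitem{CPV} F. Cardoso, G. Popov, G. Vodev: Distribution of resonances and local energy decay in the transmission problem II. \emph{Math. Res. Lett.} 6 (1999).
\bibitem{CK} D. Colton, R. Kress: \emph{Inverse Acoustic and Electromagnetic Scattering Theory}. Springer.
\bibitem{De} G. A. Deschamps: Gaussian beam as a bundle of complex rays. \emph{Electron. Lett.} 7 (1971).
\bibitem{DE} A. Dietlein, A. Elgart: Level spacing and Poisson statistics for continuum random Schr\"odinger operators. \emph{J. Eur. Math. Soc.} 23 (2021).
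\bibitem{GL} N. Garofalo, F.-H. Lin: Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. \emph{Indiana Univ. Math. J.} 35 (1986).
\bibitem{GPI} M. L. Gorodetsky, A. D. Pryamikov, V. S. Ilchenko: Rayleigh scattering in high-$Q$ microspheres. \emph{J. Opt. Soc. Am. B} 17 (2000).
\bibitem{Ku} I. Kukavica: Quantitative, uniqueness, and vortex degree estimates for solutions of the Ginzburg--Landau equation. \emph{Electron. J. Differential Equations} (2000).
\bibitem{LSW} D. Lafontaine, E. A. Spence, J. Wunsch: For most frequencies, strong trapping has a weak effect in frequency-domain scattering. \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{LZ} J.-L. Lions, E. Zuazua: A generic uniqueness result for the Stokes system and its control theoretical consequences. In: \emph{Partial Differential Equations and Applications}, Dekker, 1996.
\bibitem{Lo} A. Logunov: Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. \emph{Ann. of Math.} 187 (2018).
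\bibitem{LM} A. Logunov, E. Malinnikova: Quantitative propagation of smallness for solutions of elliptic equations. \emph{Proc. ICM 2018}.
\bibitem{MP1} A. Mantile, A. Posilicano: The point scatterer approximation for wave dynamics. arXiv:2401.17195.
\bibitem{MP2} A. Mantile, A. Posilicano: Body resonances for classical waves. arXiv:2406.17130.
\bibitem{Mi} N. Minami: Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{MS} A. Moiola, E. A. Spence: Acoustic transmission problems: wavenumber-explicit bounds and resonance-free regions. \emph{Math. Models Methods Appl. Sci.} 29 (2019).
\bibitem{PV} G. Popov, G. Vodev: Resonances near the real axis for transparent obstacles. \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{Sj} J. Sj\"ostrand: Weyl law for semi-classical resonances with randomly perturbed potentials. arXiv:1111.3549.
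\bibitem{SWZ} E. A. Spence, J. Wunsch, Y. Zou: Helmholtz quasi-resonances are unstable under most single-signed perturbations of the wave speed. arXiv:2402.00843.
\bibitem{U} K. Uhlenbeck: Generic properties of eigenfunctions. \emph{Amer. J. Math.} 98 (1976).
\bibitem{Ve} S. Vessella: A continuous dependence result in the analytic continuation problem. \emph{Forum Math.} 11 (1999).
\bibitem{X} H. Xiong: Generic simplicity of resonances in obstacle scattering. arXiv:2105.07494.
\bibitem{Zh} J. Zhu: Quantitative uniqueness of elliptic equations. \emph{Amer. J. Math.} 138 (2016).
\end{thebibliography}
\end{document}
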